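\documentclass[12pt,a4paper]{article}

\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Non-coexistence in planar first-passage competition under low moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study two infections that compete for the vertices of $\Z^2$, each spreading by first-passage percolation. H\"aggstr\"om and Pemantle conjectured that in the two-type Richardson model both infections can grow without bound only when their rates are equal. They proved this outside an unidentified countable set of ratios of the rates. We prove the conjecture in the plane. The proof covers a class of edge-weights for which we need only the moment condition of the shape theorem, and it uses no regularity of the limit shape. Its main input is a local version of the approximation of passage times by the time constant, with an error that does not depend on the position of the source. We show that this error is bounded at infinitely many points of every interface of the geodesic tree.
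\end{abstract}

\section{Introduction}

\subsection{The model}

Attach i.i.d.\ pairs $(t_e,s_e)$ of positive random variables to the nearest-neighbor edges $e$ of $\Z^2$. For a lattice path $\gamma$, let $\tau(\gamma)$ and $s(\gamma)$ be the sums of the weights $t_e$ and $s_e$ along $\gamma$, and put
\[
\tau(x,y)=\inf_{\gamma:x\to y}\tau(\gamma).
\]
The word \emph{geodesic} always refers to a minimizer for $\tau$.

Two infections, called \emph{slow} and \emph{fast}, start at time zero from the vertex $0$ and from a vertex $o\neq0$, respectively. Once a vertex is infected, it tries to pass its type across each incident edge $e$. The attempt takes time $t_e$ for the slow type and $s_e$ for the fast type. An uninfected vertex takes the type of the first attempt that reaches it, with ties broken by a fixed rule, and keeps that type forever. We write $\sigma(x)$ for the time at which $x$ is infected. \emph{Coexistence} is the event that each type infects infinitely many vertices. When $t_e$ and $s_e$ are exponential, this is the \emph{two-type Richardson model}.

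Our hypotheses are the following.
\begin{itemize}
\item[\bf (A1)] The law of $t_e$ has a density, and $\E Z^2<\infty$, where $Z$ is the minimum of four independent copies of $t_e$.
\item[\bf (A2)] For some $\kappa>1$, the weight $s_e$ has the law of $\min\{t_e/\kappa,\eta\}$, where $\eta\in(0,\infty]$ is independent of $t_e$ and $\P(\eta\le\delta)>0$ for every $\delta>0$.
\end{itemize}
The moment condition in (A1) is necessary and sufficient for the shape theorem. We use the following consequences of (A1), from \cite{CD,Kes86} (see also \cite{ADH}). Almost surely, any two vertices are joined by a unique geodesic. Each $\E\tau(0,x)$ is finite, and there is a norm $\mu$ on $\mathbb{R}^2$ such that
\begin{equation}\label{eq:tc}
\mu(x)=\lim_{n\to\infty}\frac{\E\tau(0,nx)}{n}=\inf_{n\ge1}\frac{\E\tau(0,nx)}{n}\qquad(x\in\Z^2)
\end{equation}
and, almost surely,
\begin{equation}\label{eq:shape}
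\tau(0,x)=\mu(x)+o(\|x\|_1)\qquad\text{as }\|x\|_1\to\infty .
\end{equation}

Condition (A2) holds in the Richardson model with rates $1$ and $\lambda>1$: take $1<\kappa<\lambda$ and let $\eta$ be exponential with rate $\lambda-\kappa$. More generally, suppose that $s_e$ has the law of $t_e/\lambda$, that the support of $t_e$ is an interval containing $0$, and that the hazard rate $r$ of $t_e$ makes $t\,r(t)$ strictly increasing on this interval. Then (A2) holds with $\P(\eta>t)=\P(t_e>\lambda t)/\P(t_e>\kappa t)$. Examples are the uniform law on $[0,1]$ and the laws $\P(t_e>t)=(1+t)^{-\alpha}$, which satisfy (A1) for all $\alpha>1/2$.

Only one weight of each edge affects the competition, namely the one belonging to the type of the endpoint that is infected first. The law of the process therefore depends only on the two marginal laws. From now on we take
\begin{equation}\label{eq:coupling}
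s_e=\min\{t_e/\kappa,\eta_e\},
\end{equation}
where the $\eta_e$ are i.i.d.\ copies of $\eta$, independent of $(t_e)$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Under (A1) and (A2), coexistence has probability zero.
\end{theorem}

This settles the conjecture of H\"aggstr\"om and Pemantle \cite{HP98,HP00} in the plane.

\begin{corollary}\label{cor:richardson}
Start the two-type Richardson model on $\Z^2$ from two disjoint, nonempty, finite sets, neither of which separates the other from infinity. Then coexistence has positive probability if and only if the two rates are equal.
\end{corollary}

\begin{proof}
Deijfen and H\"aggstr\"om \cite{DeH06} showed that, for given rates, the probability of coexistence is either positive for all such initial sets or zero for all of them. For two adjacent initial vertices, it is positive when the rates are equal \cite{HP98} and zero otherwise by Theorem~\ref{thm:main}.
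\end{proof}

Theorem~\ref{thm:main} rests on two results about the one-type model. Fix $\theta\in(0,1)$. An infinite self-avoiding path $(z_j)_{j\ge0}$ with $z_0=x$ is a \emph{$k$-exit from $x$ for the source $y$} if
\begin{equation}\label{eq:exit}
\tau(y,z_j)-\tau(y,x)\ge\theta\,\tau(z_0z_1\cdots z_j)-k\qquad\text{for all }j\ge0,
\end{equation}
where $z_0z_1\cdots z_j$ is the initial part of the path. Let $K(x)$ be the least positive integer $k$ with the following property: for every edge $f$, some path is a $k$-exit from $x$ for both endpoints of $f$. By K\"onig's lemma, $K(x)$ is a measurable function of $(t_e)$.

\begin{theorem}\label{thm:exit}
Assume (A1) and fix $\theta\in(0,1)$. Almost surely, $K(x)<\infty$ for all $x\in\Z^2$.
\end{theorem}

The left side of \eqref{eq:exit} is at most $\tau(x,z_j)$. So along an exit, the increment $\tau(y,z_j)-\tau(y,x)$ lies between $\theta\mu(z_j-x)$ and $\mu(z_j-x)$, up to an error that is sublinear in $\|z_j-x\|_1$ and \emph{independent of the source $y$}.

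The geodesics from $0$ form a spanning tree $\mathcal{T}$ of $\Z^2$. An \emph{interface} is an infinite sequence of distinct faces $\Phi_0,\Phi_1,\dots$ of $\Z^2$ such that $\Phi_{j-1}$ and $\Phi_j$ share an edge $f_j\notin\mathcal{T}$. Interfaces are sparse and depend on the weights, so they might conceivably stay where $K$ is large. The second result rules this out.

\begin{theorem}\label{thm:interface}
Assume (A1) and fix $\theta\in(0,1)$. Almost surely, every interface satisfies
\[
\liminf_{j\to\infty}\ \max_{x\in f_j}K(x)<\infty .
\]
\end{theorem}

We prove these in Sections~\ref{sec:exit} and~\ref{sec:interface}, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:main} as follows. If the fast type survives, it occupies an endpoint of every edge of some interface. Hence, for some $k$, it visits infinitely many vertices with $K\le k$. Near each of them it has a fixed chance of getting more than $k$ units of time ahead of $\tau(0,\cdot)$. Once it does so, it follows an exit, its lead grows linearly, and it surrounds the slow type.

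\subsection{Relation to previous works}

How well $\mu$ approximates $\tau$ has been studied since the shape theorem of Cox and Durrett \cite{CD}. Kesten \cite{Kes93} and Alexander \cite{Ale97} bounded the error in \eqref{eq:shape} by $\|x\|_1^{1/2}$ times a logarithm under exponential moments. Damron and Kubota \cite{DK} obtained bounds of this order under low moments. For rotationally invariant models, the exponent has recently been pushed below $1/2$ \cite{BSS,AB}.

Competition is a natural test of such approximations. H\"aggstr\"om and Pemantle \cite{HP98} introduced the two-type model and proved that coexistence is possible for equal rates in the plane. Garet and Marchand \cite{GM05} and Hoffman \cite{Hof05} extended this to all dimensions. For unequal rates, H\"aggstr\"om and Pemantle \cite{HP00} used the shape theorem to show that if the slow type survives, then the infected region grows at the slow speed. With monotonicity in the rates, this excludes coexistence for all but countably many ratios, though for no specified ratio. Garet and Marchand \cite{GM08} brought in the rates of convergence. They showed that if the slow type survives, the infected region obeys the fluctuation bounds of the slow type, and in the plane the fast type has density zero. Ahlberg, Deijfen and Hoffman \cite{ADH20} proved the analogue of the conjecture in a half-plane, for infections started on the boundary. To our knowledge, the conjecture itself was open in every dimension $d\ge2$; see \cite{ADH} for a survey.

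A rate of convergence locates the front only up to an error that grows with time, and a surviving fast type might lead the slow one by much less. For this reason we replace the rate by Theorem~\ref{thm:exit}, whose error does not grow with the distance from the source.

Several ingredients have predecessors. The proof of Theorem~\ref{thm:exit} combines the averaging of increments along a line, as in \cite{GM05,Hof05}, with the path-crossing trick of Alm and Wierman \cite{AW}. Related statements on the linearity of Busemann functions appear in \cite{DH14,AH}, and \cite{AH} also contains a form of Lemma~\ref{lem:uniform}. The mixed difference \eqref{eq:mixed} is an undirected relative of the difference profiles and Busemann measures of \cite{BGH,JRS}. A budget similar in spirit to Lemma~\ref{lem:count} drives the recent proof that there are no planar bigeodesics \cite{OAI1}. The spiral in Lemma~\ref{lem:win} is the one from \cite{HP00}. We do not use the strict convexity and differentiability of the exponential limit shape announced in \cite{OAI2}.

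\begin{remark}
Planarity is essential to our proofs of Theorems~\ref{thm:exit} and~\ref{thm:interface}, and we do not resolve the conjecture for $d\ge3$. Also, (A2) is stronger than the stochastic ordering assumed in \cite{GM08}. We do not improve the rates of \cite{DK}, but Theorem~\ref{thm:main} carries them over to the competition. Indeed, the losing type occupies a finite set, so the infection times of the winner differ from its one-type passage times by a bounded amount.
\end{remark}

\section{Existence of exits}\label{sec:exit}

We first find exits for finitely many distant sources surrounding the origin. Planarity will then extend the result to all sources at once.

\subsection{Two consequences of subadditivity}

\begin{lemma}\label{lem:uniform}
Almost surely,
\[
\max\bigl\{|\tau(x,y)-\mu(y-x)|:x,y\in[-n,n]^2\cap\Z^2\bigr\}=o(n).
\]
\end{lemma}

\begin{proof}
Fix $\epsilon\in(0,1)$. Call $v$ \emph{typical} if $|\tau(v,w)-\mu(w-v)|\le\epsilon\|w-v\|_1+M$ for all $w$. By \eqref{eq:shape}, we can choose $M$ so that this has positive probability. Apply the ergodic theorem in finitely many squares with sides proportional to $n$. It shows that, almost surely, for large $n$ every $x\in[-n,n]^2$ is within distance $\epsilon n$ of a typical $v$. For $y\in[-n,n]^2$ we then have
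\[
|\tau(x,y)-\mu(y-x)|\le|\tau(v,y)-\mu(y-v)|+\tau(v,x)+\mu(x-v)\le C\epsilon n+2M,
\]
where $C$ depends only on $\mu$.
\end{proof}

\begin{lemma}\label{lem:line}
Let $v\in\Z^2\setminus\{0\}$, $\epsilon>0$ and $N\ge1$. There is an integer $l\in[N,2N)$ such that
\begin{equation}\label{eq:line}
\tau(-lv,kv)-\tau(-lv,0)\ge\tau(0,kv)-\epsilon k\mu(v)
\end{equation}
holds for all $0\le k\le N$, with probability at least
\[
1-\frac{3(\E\tau(0,v)-\mu(v))}{\epsilon\mu(v)} .
\]
\end{lemma}

\begin{proof}
Put $g_j=\tau(jv,(j+1)v)+\tau(0,jv)-\tau(0,(j+1)v)\ge0$. By \eqref{eq:tc},
\[
\E\sum_{j=0}^{3N-1}g_j=3N\,\E\tau(0,v)-\E\tau(0,3Nv)\le3N\bigl(\E\tau(0,v)-\mu(v)\bigr).
\]
Call $l\in[N,2N)$ \emph{bad} if $g_l+\dots+g_{l+k-1}>\epsilon k\mu(v)$ for some $1\le k\le N$. Working from left to right, we can cover the bad integers by disjoint intervals in $[N,3N)$, on each of which the average of $g_j$ exceeds $\epsilon\mu(v)$. The number of bad integers is therefore at most $(\epsilon\mu(v))^{-1}\sum_{j<3N}g_j$. So some $l\in[N,2N)$ is bad with probability at most $3(\E\tau(0,v)-\mu(v))/(\epsilon\mu(v))$.

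If $l$ is not bad, the triangle inequality gives, for $1\le k\le N$,
\[
\tau(lv,(l+k)v)+\tau(0,lv)-\tau(0,(l+k)v)\le g_l+\dots+g_{l+k-1}\le\epsilon k\mu(v).
\]
Translating by $-lv$ gives \eqref{eq:line}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exit}}

Fix $\delta\in(0,1)$. By translation invariance, it suffices to show that $\P(K(0)<\infty)\ge1-\delta$.

\medskip\noindent\emph{Step 1: distant sources.}
Choose $\epsilon>0$ with $\theta(1+\epsilon)<1-3\epsilon$. Let $u_1,\dots,u_{8m}$ be the lattice points on the boundary of $[-m,m]^2$, listed counterclockwise, with indices modulo $8m$. Take $m\ge2$ so large that $\mu(u_{i+1}-u_i)\le\epsilon\mu(u_i)$ for all $i$. By \eqref{eq:tc}, we can then choose an integer $L$ such that the vectors $v_i=Lu_i$ satisfy
\[
\E\tau(0,v_i)\le\Bigl(1+\frac{\epsilon\delta}{24m}\Bigr)\mu(v_i)\qquad\text{for all }i .
\]
For each $N$, let $l_i\in[N,2N)$ be given by Lemma~\ref{lem:line} for $v_i$, and set $y_i=y_i(N)=-l_iv_i$. With probability at least $1-\delta$,
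\begin{equation}\label{eq:aligned}
\tau(y_i,kv_i)-\tau(y_i,0)\ge\tau(0,kv_i)-\epsilon k\mu(v_i)
\end{equation}
for all $i$ and all $0\le k\le N$. By Lemma~\ref{lem:uniform}, almost surely \eqref{eq:aligned} also holds for all $k>N$ once $N$ is large. So with probability at least $1-\delta$, there is an infinite set $\mathcal{N}$ of values of $N$ for which \eqref{eq:aligned} holds for all $i$ and all $k\ge0$. We work on this event.

\medskip\noindent\emph{Step 2: candidate exits.}
Fix $i$. Concatenate the geodesics from $kv_i$ to $(k+1)v_i$, $k\ge0$, to obtain a walk $\pi_i=(w_j)_{j\ge0}$. Let $\ell_j$ be the passage time of its first $j$ steps, and let $k=k(j)$ be the index of the geodesic that contains the step from $w_j$ to $w_{j+1}$. By the ergodic theorem, the first $k$ geodesics have total passage time $k\,\E\tau(0,v_i)+o(k)$. Hence
\begin{equation}\label{eq:walk}
\ell_j\le(1+\epsilon)k\mu(v_i)+o(k)\qquad\text{and}\qquad\tau(kv_i,w_j)=o(k).
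\end{equation}
The first bound and \eqref{eq:shape} give $\|w_j\|_1=O(k)$. The second bound and Lemma~\ref{lem:uniform} then give $w_j=kv_i+o(k)$. In particular, $\pi_i$ visits each vertex finitely often, and it makes only finitely many visits to the half-plane $H_i=\{z:z\cdot u_i\le0\}$.

Let $i'\in\{i,i+1\}$. For $N\in\mathcal{N}$, \eqref{eq:aligned} and the triangle inequality give
\[
\tau(y_{i'},w_j)-\tau(y_{i'},0)\ge\tau(0,kv_{i'})-\epsilon k\mu(v_{i'})-\tau(kv_{i'},kv_i)-\tau(kv_i,w_j).
\]
The right side does not depend on $N$. By Lemma~\ref{lem:uniform} and \eqref{eq:walk}, it is at least
\[
\bigl((1-\epsilon)^2-\epsilon\bigr)k\mu(v_i)-o(k)\ge(1-3\epsilon)k\mu(v_i)-o(k).
\]
By the choice of $\epsilon$ and \eqref{eq:walk}, there is therefore a finite random $K_0\ge0$ such that
\begin{equation}\label{eq:candidate}
\tau(y_{i'},w_j)-\tau(y_{i'},0)\ge\theta\ell_j-K_0
\end{equation}
for all $i$, both values of $i'$, all $j\ge0$ and all $N\in\mathcal{N}$.

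\medskip\noindent\emph{Step 3: arbitrary sources.}
Fix an edge $f$, and let $p$ be the center of a face containing $f$. Join $y_i$ to $y_{i+1}$ by a lattice path $\beta_i$ that stays within distance $2$ of the segment between them. The points $u_i$ and $u_{i+1}$ lie on a common side of the square, and $u_i\cdot u_{i+1}>0$. So the distance from $\beta_i$ to the origin tends to infinity with $N$, and $\beta_i\subset H_i$ for large $N$.

Let $\gamma_i$ be the geodesic between $0$ and $y_i$. Let $W_i$ be the closed walk that goes out along $\gamma_i$, follows $\beta_i$, and returns along $\gamma_{i+1}$. The winding numbers of the $W_i$ around $p$ add up to that of $\beta_1\cdots\beta_{8m}$, which is $1$ for large $N$. Hence there is an index $i$ such that $W_i$ has nonzero winding number around $p$ for infinitely many $N\in\mathcal{N}$. Fix this $i$ and consider only these $N$. Every unbounded walk that starts at an endpoint of $f$ shares a vertex with $W_i$.

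Let $y$ be an endpoint of $f$, and let $w_j$ be a point of $\pi_i$ with $\theta\ell_j>K_0$. Consider the geodesic from $y$ to $w_j$, followed by the remainder of $\pi_i$. This walk does not depend on $N$ and makes finitely many visits to $H_i$, so it avoids $\beta_i$ when $N$ is large. By \eqref{eq:candidate}, we have $\tau(y_{i'},\cdot)>\tau(y_{i'},0)$ on the remainder of $\pi_i$, for both values of $i'$. The remainder therefore avoids $\gamma_i$ and $\gamma_{i+1}$. It follows that the geodesic from $y$ to $w_j$ meets $\gamma_{i'}$ at a vertex $z$, for some $i'\in\{i,i+1\}$. Two applications of the triangle inequality give
\begin{align*}
\tau(y,w_j)-\tau(y,0)&\ge\tau(z,w_j)-\tau(z,0)\\
&\ge\tau(y_{i'},w_j)-\tau(y_{i'},0)\ge\theta\ell_j-K_0 .
\end{align*}
If instead $\theta\ell_j\le K_0$, then $\tau(y,w_j)-\tau(y,0)\ge-\ell_j\ge\theta\ell_j-2K_0/\theta$. Thus
\[
\tau(y,w_j)-\tau(y,0)\ge\theta\ell_j-2K_0/\theta
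\]
for all $j$ and both endpoints $y$ of $f$. Erasing the loops of $\pi_i$ only lowers the passage time to each remaining vertex, so it produces an exit for both endpoints. Since $K_0$ does not depend on $f$, we obtain $K(0)\le2K_0/\theta+1$. \qed

\section{Interfaces}\label{sec:interface}

Theorem~\ref{thm:interface} does not involve $(s_e)$, so we may assume (A2) and \eqref{eq:coupling}. We prove a slightly stronger statement, which is needed in Section~\ref{sec:main}.

Choose $\xi>0$ with $\E e^{-\xi s_e}\le1/8$, and put $a=\xi^{-1}\log(3/2)$. Summing over the finite self-avoiding paths $\gamma$ from a given vertex, with $\#\gamma$ the number of edges, we get
\[
\E\sum_\gamma e^{\xi(a\#\gamma-s(\gamma))}\le\sum_{n\ge0}4^n(3/16)^n<\infty .
\]
Put $C_1=\mu(1,0)+1$. Let $\Xi(x)$ be the least integer $k\ge K(x)$ such that
\begin{equation}\label{eq:regular}
\tau(x,z)\le C_1\|z-x\|_1+k\qquad\text{and}\qquad s(\gamma)\ge a\#\gamma-k
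\end{equation}
for all vertices $z$ and all finite self-avoiding paths $\gamma$ from $x$. The field $\Xi$ is stationary. It is almost surely finite by Theorem~\ref{thm:exit}, \eqref{eq:shape} and the estimate above. For an edge $f$, let $\Xi(f)$ be the larger of the values at its endpoints.

We record two simple properties. Since $s_e\le t_e$,
\begin{equation}\label{eq:lower}
\Xi(x)\le k\quad\Longrightarrow\quad\tau(x,z)\ge a\|z-x\|_1-k\quad\text{for all }z .
\end{equation}
Also, if a single weight $t_e$ is changed by $h$, with $(\eta_e)$ fixed, then each passage time in \eqref{eq:exit} and \eqref{eq:regular} changes by at most $|h|$. So every $\Xi(x)$ changes by at most $3|h|+1$.

\begin{proposition}\label{prop:interface}
Almost surely, every interface satisfies $\liminf_j\Xi(f_j)<\infty$.
\end{proposition}

Since $K\le\Xi$, this implies Theorem~\ref{thm:interface}. The proof is completed in Section~\ref{sec:proofprop}.

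\subsection{Counting edges on a level line}

We identify each edge with its midpoint when measuring distances. For a set $A$ of vertices, $\partial A$ is the set of edges with exactly one endpoint in $A$. For an ordered edge $f=(x,x')$ and $c\in\mathbb{R}$, let
\[
A(f,c)=\{v\in\Z^2:\tau(x,v)-\tau(x',v)<c\}.
\]
Its boundary is empty unless $|c|\le\tau(x,x')$.

\begin{lemma}\label{lem:count}
For each integer $k\ge1$ there is a deterministic constant $C_2=C_2(k)$ such that, almost surely, for all $f$, $c$ and $n\ge1$,
\[
\#\{e\in\partial A(f,c):\ \Xi(e)\le k,\ \|e-f\|_1\le n\}\le C_2n .
\]
\end{lemma}

\begin{proof}
Write $A=A(f,c)$ and $\phi(v)=\min\{\tau(x,v),\tau(x',v)+c\}$. Then $\phi=\tau(x,\cdot)$ on $A$ and $\phi=\tau(x',\cdot)+c$ off $A$. By the triangle inequality, the geodesic from $x$ to a point of $A$ stays in $A$, and the geodesic from $x'$ to a point outside $A$ stays outside $A$.

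Consider an edge $e=\{y,y'\}$ with $y\in A$, $y'\notin A$ and $\Xi(e)\le k$. Its \emph{height} is $h=\lfloor\phi(y)\rfloor$. If $\|e-f\|_1\le n$, then $0\le h\le C_1(n+1)+k$ by \eqref{eq:regular}. So it suffices to bound the number of such edges of a given height $h$ by a constant depending only on $k$.

Put $b=C_1+k+1$ and $R=1+(2b/\theta+k)/a$. Since $|\phi(y)-\phi(y')|\le\tau(y,y')\le C_1+k$, both $\phi(y)$ and $\phi(y')$ lie in $[h-b,h+b]$. We attach three paths to $e$.
\begin{itemize}
\item Take the geodesic from $x$ to $y$ and the geodesic from $x'$ to $y'$. The function $\phi$ increases along each. Their \emph{lower parts} consist of the vertices with $\phi<h-b$, and their \emph{upper parts} consist of the other vertices. On the upper parts, $h-b\le\phi\le h+b$.
\item Take a path $\pi=(z_j)$ that is a $k$-exit from $y$ for both $x$ and $x'$. By \eqref{eq:exit},
\[
\phi(z_j)\ge h+\theta\,\tau(z_0\cdots z_j)-k .
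\]
Its \emph{tail} consists of the $z_j$ with $\theta\,\tau(z_0\cdots z_j)>2b$. We have $\phi\ge h-b$ on all of $\pi$, and $\phi>h+b$ on the tail.
\end{itemize}
The vertices of the upper parts, and the vertices of $\pi$ outside the tail, are within passage time $2b/\theta$ of $y$ or $y'$. By \eqref{eq:lower}, they lie within $\ell^1$-distance $R$ of $y$.

Suppose there were three such edges $e_1,e_2,e_3$ of height $h$ whose endpoints $y_1,y_2,y_3\in A$ are at distance greater than $2R$ from one another and greater than $R+1$ from $x$. Then each of the six lower parts contains its starting point, $x$ or $x'$. Define the following sets.
\begin{itemize}
\item $U$ is the union of the three lower parts from $x$, and $U'$ is the union of the three lower parts from $x'$. These sets are connected, with $U\subset A$ and $U'\cap A=\emptyset$, and $\phi<h-b$ on both.
\item $V$ is the union of the three tails and the complement of a box so large that $\phi>h+b$ outside it. This set is connected, and $\phi>h+b$ on it.
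\item $N_i$ consists of the two upper parts attached to $e_i$, together with the vertices of its exit that precede the first visit of the exit to $V$. This set is connected and lies within distance $R$ of $y_i$. It avoids $V$, and $\phi\ge h-b$ on it.
\end{itemize}
These six connected sets are pairwise disjoint, and each $N_i$ is adjacent to each of $U$, $U'$ and $V$. So $K_{3,3}$ is a minor of $\Z^2$, which contradicts planarity.

Hence the endpoints in $A$ of the edges of height $h$ are covered by one ball of radius $R+1$ and two balls of radius $2R$. This gives the required bound.
\end{proof}

\subsection{Exchanging source and target}

Call a set $\mathcal{S}$ of edges \emph{tame} if
\[
\inf_{M\ge1}\ \liminf_{n\to\infty}\ \frac1n\#\{f\in\mathcal{S}:\|f\|_1\le n,\ \Xi(f)>M\}=0 .
\]
This property is unaffected if distances are measured from another point, or if $\Xi$ is changed by a bounded amount.

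\begin{lemma}\label{lem:levels}
Fix an ordered edge $e$. Almost surely, $\partial A(e,c)$ is tame for Lebesgue almost every $c$.
\end{lemma}

\begin{proof}
For $e=(y,y')$ and $f=(x,x')$, put
\begin{equation}\label{eq:mixed}
\Delta(e,f)=|\tau(y,x)-\tau(y',x)-\tau(y,x')+\tau(y',x')| .
\end{equation}
This quantity does not depend on the orderings and is symmetric in $e$ and $f$. Moreover,
\[
\Delta(e,f)=\int\one\{f\in\partial A(e,c)\}\,dc=\int\one\{e\in\partial A(f,c)\}\,dc .
\]
The second formula and Lemma~\ref{lem:count} give, for every $f=(x,x')$,
\begin{equation}\label{eq:budget}
\sum_{e':\,\|e'-f\|_1\le n}\Delta(e',f)\,\one\{\Xi(e')\le k\}\le2C_2n\,\tau(x,x').
\end{equation}

Let $Q_{n,M}(c)$ be the number of $f\in\partial A(e,c)$ with $\|f-e\|_1\le n$ and $\Xi(f)>M$. By the first formula,
\[
\E\Bigl[\one\{\Xi(e)\le k\}\int Q_{n,M}(c)\,dc\Bigr]
=\sum_{f:\,\|f-e\|_1\le n}\E\bigl[\Delta(e,f)\,\one\{\Xi(e)\le k,\ \Xi(f)>M\}\bigr].
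\]
In each term, translate the pair $(e,f)$ so that $f$ becomes $\{0,v\}$ with $v=(1,0)$ or $v=(0,1)$. For each $v$, the resulting translates of $e$ are distinct. So by \eqref{eq:budget}, the right side is at most $n\,\epsilon_k(M)$, where
\[
\epsilon_k(M)=2C_2\sum_{v\in\{(1,0),(0,1)\}}\E\bigl[\tau(0,v)\,\one\{\Xi(\{0,v\})>M\}\bigr].
\]
By dominated convergence, $\epsilon_k(M)\to0$ as $M\to\infty$. Fatou's lemma now gives
\[
\E\Bigl[\one\{\Xi(e)\le k\}\int\inf_M\liminf_{n\to\infty}\frac{Q_{n,M}(c)}{n}\,dc\Bigr]=0 .
\]
Since $k$ is arbitrary, the lemma follows.
\end{proof}

An interface of $\mathcal{T}$ corresponds to one particular level $c$. The density of $t_e$ lets us treat this level as a generic one.

\begin{lemma}\label{lem:desc}
Almost surely, for every ordered edge $e=(z,y)$, the boundary of
\[
D(z,y)=\{v:\tau(z,v)=t_e+\tau(y,v)\}
\]
is tame.
\end{lemma}

\begin{proof}
Fix $e$. Let $\tau^e$ be the passage time over paths that avoid $e$, and put $\psi(v)=\tau^e(z,v)-\tau^e(y,v)$. We have
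\[
\tau(z,v)=\min\{\tau^e(z,v),\ t_e+\tau^e(y,v)\},
\]
and likewise with $z$ and $y$ exchanged. Hence
\begin{equation}\label{eq:clip}
\tau(z,v)-\tau(y,v)=\max\{-t_e,\ \min\{\psi(v),t_e\}\}.
\end{equation}
In particular, $D(z,y)=\{\psi\ge t_e\}$.

Replace $t_e$ by an independent copy $\tilde t_e$, and mark quantities in the new environment by a tilde. The variable $t_e$ is independent of the new environment and has a density. By Lemma~\ref{lem:levels} and Fubini's theorem, $\partial\tilde A(e,t_e)$ is almost surely tame with respect to $\tilde\Xi$. Since $|\tilde\Xi-\Xi|\le3|\tilde t_e-t_e|+1$, it is also tame with respect to $\Xi$.

On the event $\{\tilde t_e>t_e\}$, formula \eqref{eq:clip} in the new environment gives $\tilde A(e,t_e)=\{\psi<t_e\}$. This is the complement of $D(z,y)$, so $\partial D(z,y)$ is almost surely tame on this event. Given the original environment, the event almost surely has positive conditional probability. Tameness of $\partial D(z,y)$ depends only on the original environment, so it holds almost surely.
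\end{proof}

\subsection{Proof of Proposition~\ref{prop:interface}}\label{sec:proofprop}

Root $\mathcal{T}$ at $0$, and count each vertex among its own ancestors and descendants.

\begin{lemma}\label{lem:tree}
Almost surely, every face is the first face of some interface, and every interface has the following two properties.
\begin{itemize}
\item[(a)] For each $j$, every unbounded walk from a corner of $\Phi_0$ visits an ancestor of an endpoint of $f_j$.
\item[(b)] There are a vertex $z$ and a child $y$ of $z$ such that $f_j\in\partial D(z,y)$ for all large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Join two faces if they share an edge that is not in $\mathcal{T}$. The resulting graph has no cycle, because $\mathcal{T}$ is connected. It has no finite component, because $\mathcal{T}$ has no cycle. So it is a forest in which every face starts an infinite path. This is the first assertion.

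Given an interface, let $\Gamma_j$ be the circuit formed by $f_j$ and the path in $\mathcal{T}$ between its endpoints. Every vertex of $\Gamma_j$ is an ancestor of an endpoint of $f_j$. Any interface can cross $\Gamma_j$ only at $f_j$, and it ends up outside $\Gamma_j$. Therefore a face is inside $\Gamma_j$ exactly when an interface starting from it crosses $f_j$. In particular, $\Phi_0$ is inside $\Gamma_j$, and (a) follows.

Two paths in a forest intersect in a path, if at all. So for each face, the set of $j$ for which it is inside $\Gamma_j$ is an interval. An edge belongs to $\Gamma_j$ exactly when just one of its two faces is inside $\Gamma_j$. Hence
\begin{equation}\label{eq:eventually}
\text{for each edge $e$, the indicator $\one\{e\in\Gamma_j\}$ is eventually constant in $j$.}
\end{equation}

Let $z_j$ be the vertex of $\Gamma_j$ closest to the root. It is an ancestor of all vertices of $\Gamma_j$. We claim that $\tau(0,z_j)$ is bounded in $j$. Take a fixed path from a corner of $\Phi_0$ to $0$, and continue it by a $K(0)$-exit from $0$ for both endpoints of $f_j$. This walk meets $\Gamma_j$ at a vertex $w$, which is an ancestor of an endpoint $x$ of $f_j$. If $w$ lies on the exit, then \eqref{eq:exit} gives
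\[
-\tau(0,w)=\tau(x,w)-\tau(x,0)\ge-K(0).
\]
Otherwise $w$ lies on the fixed path. In both cases $\tau(0,w)$ is bounded independently of $j$, and $\tau(0,z_j)\le\tau(0,w)$. This proves the claim.

The vertices $z_j$ thus range over a finite set. By \eqref{eq:eventually}, for all large $j$ the vertex $z_j$ equals a fixed vertex $z$, and $\Gamma_j$ contains a fixed edge from $z$ to a child $y$. Both endpoints of $f_j$ are then descendants of $z$, and exactly one is a descendant of $y$. By uniqueness of geodesics, a descendant of $z$ belongs to $D(z,y)$ if and only if it is a descendant of $y$. This proves (b).
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:interface}]
Suppose that $\Xi(f_j)\to\infty$ along some interface, and take $z$ and $y$ from Lemma~\ref{lem:tree}(b). The edges $f_j$ are distinct, and $\|f_{j+1}-f_j\|_1=1$. So for each $M$, the set $\partial D(z,y)$ contains at least $n-O(1)$ edges $f$ with $\|f\|_1\le n$ and $\Xi(f)>M$. This contradicts Lemma~\ref{lem:desc}.
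\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix $\theta\in(1/\kappa,1)$, and define $K$ and $\Xi$ with this value of $\theta$. By \eqref{eq:regular}, only finitely many vertices are infected by any given time. We call $\tau(0,x)-\sigma(x)$ the \emph{lead} at $x$.

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{itemize}
\item[(a)] The lead is nonnegative everywhere, and a vertex with positive lead is fast.
\item[(b)] Let $z_0$ be fast, and let $z_0,\dots,z_m$ be a walk such that
\[
\sigma(z_0)+s(z_0\cdots z_j)<\tau(0,z_j)\qquad\text{for }1\le j\le m .
\]
Then every $z_j$ is fast, and $\sigma(z_j)\le\sigma(z_0)+s(z_0\cdots z_j)$.
\item[(c)] Every descendant in $\mathcal{T}$ of a fast vertex is fast.
\end{itemize}
\end{lemma}

\begin{proof}
Since $s_e\le t_e$, we have $\sigma(x')\le\sigma(x)+t_e$ for every edge $e=\{x,x'\}$. Hence $\sigma\le\tau(0,\cdot)$. A slow vertex $x$ is infected along a path of slow vertices from $0$, so $\sigma(x)\ge\tau(0,x)$. This proves (a).

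If $z_j$ is fast and $e=\{z_j,z_{j+1}\}$, then $\sigma(z_{j+1})\le\sigma(z_j)+s_e$. So (b) follows from (a) by induction. Finally, if $x$ is fast and $x'$ is a child of $x$, joined to it by $e$, then
\[
\sigma(x')\le\sigma(x)+s_e<\tau(0,x)+t_e=\tau(0,x').
\]
Thus $x'$ is fast, which proves (c).
\end{proof}

\begin{lemma}\label{lem:win}
Almost surely, if the lead at some vertex $x$ exceeds $K(x)$, then the slow type infects only finitely many vertices.
\end{lemma}

\begin{proof}
The vertex $x$ is fast. Let $(z_j)$ be a $K(x)$-exit from $x$ for the source $0$. By \eqref{eq:exit} and \eqref{eq:coupling},
\[
\tau(0,z_j)-\sigma(x)-s(z_0\cdots z_j)>(\theta-1/\kappa)\,\tau(z_0\cdots z_j).
\]
By Lemma~\ref{lem:basic}(b), every $z_j$ is fast and has lead at least $(\theta-1/\kappa)\tau(x,z_j)$. Put $\rho=(\theta-1/\kappa)/2$. By \eqref{eq:shape}, there are fast vertices $z$ with $n:=\mu(z)$ arbitrarily large and with lead at least $\rho n$.

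Let $P$ be the $\mu$-length of the curve $\{\mu=1\}$, and put $\alpha=1/(\kappa-1)$. We show that, for such a $z$ with $n$ large, every vertex $w$ with
\begin{equation}\label{eq:shell}
|\mu(w)-e^{\alpha P}n|\le\mu(1,0)
\end{equation}
is fast. These vertices separate $0$ from infinity, and the slow vertices form a connected set containing $0$. So this will prove the lemma.

Let $q:[0,P]\to\{\mu=1\}$ run from $z/n$ to $w/\mu(w)$ with $\mu$-speed at most $1$, and put $p(r)=ne^{\alpha r}q(r)$. For $r<r'$,
\begin{equation}\label{eq:spiral}
\mu\bigl(p(r')-p(r)\bigr)\le\int_r^{r'}n(\alpha+1)e^{\alpha u}\,du=\kappa\bigl(\mu(p(r'))-\mu(p(r))\bigr).
\end{equation}
Choose an integer $J$, independent of $n$ and $w$, such that the right side is at most $\rho n/5$ whenever $r'-r=P/J$. Choose vertices $w_0=z,w_1,\dots,w_J=w$ with $w_i$ within a bounded distance of $p(iP/J)$. By \eqref{eq:spiral} and Lemma~\ref{lem:uniform}, for large $n$ and uniformly in $w$,
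\begin{align*}
\kappa^{-1}\tau(w_i,w_{i+1})&\le\tau(0,w_{i+1})-\tau(0,w_i)+o(n),\\
\tau(w_i,w_{i+1})&\le\rho n/4 .
\end{align*}
Follow the geodesics from $w_i$ to $w_{i+1}$ in turn. At each vertex $v$ of this walk, consider $\tau(0,v)-\sigma(z)-s(\gamma)$, where $\gamma$ is the part of the walk traversed so far. By the first inequality, this quantity is at least $\rho n-o(n)$ at each $w_i$. By the second, it drops by at most $2\tau(w_i,w_{i+1})\le\rho n/2$ between $w_i$ and $w_{i+1}$. So it stays positive, and $w$ is fast by Lemma~\ref{lem:basic}(b).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Let $\mathcal{W}$ be the event that the slow type infects only finitely many vertices. For an integer $k\ge1$, let $\mathcal{G}_k$ be the event that infinitely many fast vertices $x$ have $\Xi(x)\le k$.

We first show that, almost surely, some $\mathcal{G}_k$ occurs if the fast type infects infinitely many vertices. The fast vertices form a connected set containing $o$, so in this case there is an infinite self-avoiding path of fast vertices from $o$. Take an interface whose first face has $o$ as a corner. By Lemma~\ref{lem:tree}(a), for each $j$ the path visits an ancestor of an endpoint of $f_j$. That endpoint is fast by Lemma~\ref{lem:basic}(c). Proposition~\ref{prop:interface} now shows that some $\mathcal{G}_k$ occurs.

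It remains to prove that $\P(\mathcal{G}_k\setminus\mathcal{W})=0$ for each $k$. List the vertices in order of infection as $x_1,x_2,\dots$, with ties broken by a fixed rule. Let $\mathcal{F}_n$ be generated by all the weights $t_e$, the vertices $x_1,\dots,x_n$, and the variables $\eta_e$ on the edges incident to $x_1,\dots,x_{n-1}$. The identity, type and infection time of $x_n$ are determined by the $t_e$ and these $\eta_e$. So, given $\mathcal{F}_n$, the remaining $\eta_e$ are still i.i.d.\ copies of $\eta$. Together, the $\sigma$-fields $\mathcal{F}_n$ generate all the weights.

Put $M=\lceil(2k+3)/a\rceil$. Let $E_n$ be the event that $x_n$ is fast and that there is a self-avoiding path $z_0=x_n,z_1,\dots,z_m$, with $1\le m\le M$, which avoids $x_1,\dots,x_{n-1}$ and satisfies
\begin{equation}\label{eq:chance}
\begin{gathered}
\tau(0,z_j)\ge\sigma(x_n)+1/M\quad\text{for }1\le j\le m,\\
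\tau(0,z_m)\ge\sigma(x_n)+k+2,\qquad K(z_m)\le k .
\end{gathered}
\end{equation}
Since $K$ depends only on $(t_e)$, the event $E_n$ belongs to $\mathcal{F}_n$.

On $E_n$, choose the first such path in a fixed ordering. None of its edges is incident to $x_1,\dots,x_{n-1}$. So, with conditional probability at least
\[
p_k=\P\bigl(\eta\le1/(2M^2)\bigr)^M>0,
\]
all of its edges have $\eta_e\le1/(2M^2)$. In that case $s(z_0\cdots z_m)\le1/(2M)$. By \eqref{eq:chance} and Lemma~\ref{lem:basic}(b), the lead at $z_m$ is then at least $k+1>K(z_m)$. Lemma~\ref{lem:win} therefore gives
\[
\P(\mathcal{W}\mid\mathcal{F}_n)\ge p_k\qquad\text{on }E_n .
\]
By L\'evy's zero-one law, $\P(\mathcal{W}\mid\mathcal{F}_n)\to\one_{\mathcal{W}}$ almost surely. Hence $\mathcal{W}$ occurs almost surely on the event that $E_n$ occurs for infinitely many $n$.

Finally, we check that $\mathcal{G}_k$ implies this event. Let $x$ be a fast vertex with $\Xi(x)\le k$ and $\|x-o\|_1\ge M$. Let $w_0,\dots,w_M=x$ be the last $M+1$ vertices of the path along which $x$ was infected. They are all fast, and $\sigma(w_{j+1})-\sigma(w_j)$ is the weight $s_e$ of the edge between $w_j$ and $w_{j+1}$. By \eqref{eq:regular},
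\[
\sigma(x)-\sigma(w_0)\ge aM-k\ge k+3 .
\]
Let $i$ be the first index with $\sigma(w_{i+1})-\sigma(w_i)\ge1/M$. Such an index exists, and $\sigma(w_i)-\sigma(w_0)<1$. By Lemma~\ref{lem:basic}(a),
\begin{align*}
\tau(0,w_j)&\ge\sigma(w_j)\ge\sigma(w_i)+1/M\qquad\text{for }j>i,\\
\tau(0,x)&\ge\sigma(x)\ge\sigma(w_i)+k+2 .
\end{align*}
The vertices $w_{i+1},\dots,w_M$ are infected strictly after $w_i$, and $K(x)\le k$. So $E_n$ occurs for the index $n$ with $x_n=w_i$. Since $\|w_i-x\|_1\le M$, infinitely many such vertices $x$ give infinitely many indices $n$. Thus $\P(\mathcal{G}_k\setminus\mathcal{W})=0$, and coexistence has probability zero.
\end{proof}

\end{document}
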